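\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\I{\mathcal{I}}
\newcommand\J{\mathcal{J}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\cL{\mathcal{L}}
\newcommand\cFK{c_{\mathrm{FK}}}
\newcommand\cHJ{c_{\mathrm{HJ}}}
\newcommand\cIP{c_{\mathrm{IP}}}
\newcommand\dc{d_{\angle}}
\newcommand\cdc{\operatorname{conv}d_{\angle}}

\begin{document}

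\title[The Furstenberg--Katznelson constant and corners]{The Furstenberg--Katznelson constant for two commuting IP systems and for lines on three letters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the IP Szemer\'edi theorem of Furstenberg and Katznelson, for every $\delta\in(0,1]$ there is a largest constant $\cFK(\delta)>0$ such that
$$\sup_\alpha\mu(A\cap T_\alpha^{-1}A\cap S_\alpha^{-1}A)\ge \cFK(\delta)$$
for all commuting IP systems $(T_\alpha),(S_\alpha)$ and all sets with $\mu(A)\ge\delta$. We show that $\cFK$ is the lower convex envelope of the least density of corners in finite abelian groups. The same function is the optimal constant for $\Z^2$-actions along IP sets of integers, and the optimal correlation constant in the density Hales--Jewett theorem on three letters (Theorem \ref{exact}). These identities come from a transference principle: combinatorial lines on three letters satisfy the same linear inequalities as corners (Theorem \ref{transfer}). Combined with the corners theorem of Jaber, Liu, Lovett, Ostuni and Sawhney, they show that the IP Roth constant of the integers is quasipolynomial in $\delta$ (Theorem \ref{quantitative}). We also prove that the transference principle is false on four letters.
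\end{abstract}

\maketitle

\section{Introduction}\label{intro}
\subsection{Overview}
The IP Szemer\'edi theorem \cite{FK85} strengthens the multidimensional Szemer\'edi theorem by confining the common difference to a prescribed set of finite sums. The density Hales--Jewett theorem \cite{FK89,FK91} is stronger still. Each of these theorems has an optimal constant, and one would like to know how much of the constant is lost at each strengthening. Uniform constants for Szemer\'edi's theorem go back to \cite{BHMP}. Shalom \cite{Shalom} recently studied the optimal constants for progressions in vector spaces over finite fields, building on work with Kra \cite{KS}. He compares them with the convex envelope of a density function on compact groups. We take this point of view from \cite{Shalom}, but we use none of the results there.

We show that for patterns of three points nothing is lost. The optimal constant for two commuting IP systems, and even the one for combinatorial lines, is determined by corners in finite abelian groups. No assumption is made on the acting group or on the IP set. We do not determine the constants for four or more points, where we show that a new obstruction appears.

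The first four sections contain the background and the statements.
\begin{itemize}
\item Section \ref{intro} recalls the known bounds for corners and for combinatorial lines.
\item Section \ref{constants} defines the constants.
\item Section \ref{results} states the main theorems and deduces the quantitative one from the qualitative ones.
\item Section \ref{questions} lists the problems that we leave open.
\end{itemize}
The proof of the transference principle takes up Sections \ref{averages}--\ref{proofs}. Section \ref{averages} sets up averages along lines, Section \ref{characteristic} finds their characteristic factors, and Section \ref{joint} shows that these factors are coupled through a compact abelian group. Section \ref{proofs} completes the argument. The Appendix treats four letters.

\subsection{On the corners theorem}
Let $G$ be a finite abelian group. The \emph{corner density} of a set $B\subseteq G^2$ is
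$$\E_{x,y,h\in G}\,1_B(x,y)1_B(x+h,y)1_B(x,y+h).$$
Ajtai and Szemer\'edi \cite{AS} proved that dense subsets of the integer grid contain corners with $h\neq0$. Solymosi's proof \cite{Solymosi} by triangle removal bounds the corner density from below uniformly in $G$. Shkredov \cite{Shkredov} obtained a doubly logarithmic bound for corner-free sets, and Jaber, Liu, Lovett, Ostuni and Sawhney obtained a quasipolynomial one.

\begin{theorem}[The corners theorem of \cite{JLLOS}, in counting form]\label{jllos}
There is an absolute constant $C_0$ such that, for every finite abelian group $G$, every $B\subseteq G^2$ of density at least $\delta$ has corner density at least $\exp(-C_0\log^{C_0}(2/\delta))$.
\end{theorem}

The statement displayed as \cite[Theorem 1.1]{JLLOS} is the consequence for corner-free sets. We need the count of corners with which the density increment argument of that paper ends. Theorem \ref{jllos} enters only in the lower bound of Theorem \ref{quantitative}.

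In the opposite direction, Behrend's construction \cite{Behrend} gives, for odd $N$, a subset of $\Z/N\Z$ of density $\exp(-O(\sqrt{\log N}))$ with no non-trivial three-term progression.

\subsection{The Hales--Jewett analogue}
Put $L=\{0,1,2\}$. A \emph{line} in $L^n$ is a word $\ell\in(L\cup\{*\})^n$ containing at least one wildcard $*$. For $a\in L$, the point $\ell(a)$ is obtained by replacing every wildcard with $a$. Furstenberg and Katznelson \cite{FK89} proved that dense subsets of $L^n$ contain all three points of some line. This implies the corners theorem by a short argument.

Progress in the converse direction has come from adapting proofs. Polymath \cite{Polymath} adapted the argument of Ajtai and Szemer\'edi, and Austin \cite{AustinDHJ} used an infinitary removal lemma. Bhangale, Khot, Liu and Minzer \cite{BKLM} adapted Shkredov's argument and showed that line-free sets have density $O((\log\log\log\log n)^{-c})$. By averaging, their theorem bounds the constants of this paper from below by the reciprocal of a five-fold exponential in $\delta^{-O(1)}$. This is the best earlier bound for $\cFK$ that we know of in the literature. The idea that lines on three letters should be governed exactly by corners appears, for line-free sets, in Polymath's ``hyper-optimistic'' conjecture \cite{PolymathMoser}. Theorem \ref{exact} is a counterpart for correlations and does not settle that conjecture.

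Several ideas in our proof come from earlier work. Insensitive factors are central in \cite{AustinDHJ,Polymath}; see also Dodos and Tyros \cite{DT}. The extension in Section \ref{characteristic} combines Polymath's correlation argument with the energy maximization behind Austin's sated extensions. Proposition \ref{structure} is an analogue of the description of three invariant factors of a $\Z^2$-action in \cite{AustinPleasant}, and it is close in spirit to the inverse theorems of \cite{BKLM}. The random colouring in Section \ref{proofs} adds a group coordinate to a construction of Mandache \cite{Mandache}; compare Chu \cite{Chu}.

\section{The constants}\label{constants}
\subsection{The Furstenberg--Katznelson constant}
The letter $\alpha$ always denotes a non-empty finite subset of $\N$. Let $T_1,S_1,T_2,S_2,\dots$ be commuting invertible measure-preserving transformations of a probability space $(X,\mu)$. They generate the \emph{commuting IP systems} $T_\alpha=\prod_{i\in\alpha}T_i$ and $S_\alpha=\prod_{i\in\alpha}S_i$. For a sequence $(\gamma_i)$ in an abelian group we write $\gamma_\alpha=\sum_{i\in\alpha}\gamma_i$.

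\begin{definition}[Furstenberg--Katznelson constants]
For $\delta\in[0,1]$ let
$$\cFK(\delta)=\inf\ \sup_\alpha\ \mu(A\cap T_\alpha^{-1}A\cap S_\alpha^{-1}A),$$
where the infimum is over all pairs of commuting IP systems and all $A$ with $\mu(A)\ge\delta$. Restricting the infimum gives two further constants.
\begin{itemize}
\item[(i)] For $\cFK(\delta,\Z)$ we require $T_i=T^{\gamma_i}$ and $S_i=S^{\gamma_i}$, where $T$ and $S$ commute and the $\gamma_i$ are positive integers.
\item[(ii)] For the \emph{IP Roth constant} $\cIP(3,\delta,\Gamma)$ of a countable abelian group $\Gamma$ we require $T_i=T^{\gamma_i}$ and $S_i=T^{2\gamma_i}$, where $T$ is an action of $\Gamma$ and $\gamma_i\in\Gamma$.
\end{itemize}
\end{definition}

The constant in (ii) is called $\cIP^{\mathrm{rec}}(3,\delta,\Gamma)$ in \cite{Shalom}. Lower bounds for these constants pass to sets of positive density by the Furstenberg correspondence principle.

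\subsection{The Hales--Jewett constant}
\begin{definition}[Hales--Jewett constant]
For $\delta\in[0,1]$ let
$$\cHJ(\delta)=\sup_n\ \inf\ \max_\ell\ \mu(A_{\ell(0)}\cap A_{\ell(1)}\cap A_{\ell(2)}).$$
The infimum is over all families $(A_w)_{w\in L^n}$ of events of measure at least $\delta$ in a probability space, and the maximum is over the lines of $L^n$.
\end{definition}

Taking $A_w=\big(\prod_{w_i=1}T_i\prod_{w_i=2}S_i\big)^{-1}A$ gives the first inequality below, and the other two hold by definition:
\begin{equation}\label{trivial}
\cHJ(\delta)\le\cFK(\delta)\le\cFK(\delta,\Z),\qquad \cFK(\delta)\le\cIP(3,\delta,\Gamma).
\end{equation}

\subsection{The corner density function}
\begin{definition}[Corner laws and corner density]
Let $C$ be a finite set of colours. A \emph{corner law} is the distribution on $C^3$ of
$$\big(\kappa(x,y),\ \kappa(x+h,y),\ \kappa(x,y+h)\big),$$
where $G$ is a finite abelian group, $\kappa:G^2\to C$ is any map, and $x,y,h\in G$ are independent and uniform.

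Let $\dc(\delta)$ be the infimum of the corner densities of sets $B\subseteq G^2$ with $|B|\ge\delta|G|^2$, over all finite abelian $G$. Let $\cdc$ be the largest convex function on $[0,1]$ that lies below $\dc$.
\end{definition}

Equivalently,
\begin{equation}\label{envelope}
\cdc(\delta)=\inf\{\tau\dc(\delta_1)+(1-\tau)\dc(\delta_2):\ \tau\delta_1+(1-\tau)\delta_2=\delta\},
\end{equation}
where $\tau,\delta_1,\delta_2\in[0,1]$.

\section{Main results}\label{results}
\subsection{Qualitative results}
For a colouring $\chi:L^n\to C$ and a line $\ell$, write $\chi(\ell)=(\chi(\ell(a)))_{a\in L}\in C^3$. A \emph{random colouring} may have any distribution.

\begin{theorem}[Transference from corners to lines]\label{transfer}
Let $C$ be finite and let $\Psi:C^3\to\R$. The following are equivalent.
\begin{itemize}
\item[(i)] $\int\Psi\,d\lambda\ge0$ for every corner law $\lambda$.
\item[(ii)] For every $\varepsilon>0$ there is an $n$ such that, for every random colouring $\chi:L^n\to C$, some fixed line $\ell$ satisfies $\E\,\Psi(\chi(\ell))\ge-\varepsilon$.
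\end{itemize}
\end{theorem}

Two colours suffice to identify the constants.

\begin{theorem}[The value of the constants]\label{exact}
For every $\delta\in[0,1]$,
$$\cHJ(\delta)=\cFK(\delta)=\cFK(\delta,\Z)=\cdc(\delta).$$
\end{theorem}

\begin{remark}
Theorem \ref{exact} deduces the density Hales--Jewett theorem on three letters from the counting form of the corners theorem, used as a black box. It also shows that the value $\cdc(\delta)-\varepsilon$ is reached by some $\alpha\subseteq\{1,\dots,n\}$, where $n$ depends only on $\delta$ and $\varepsilon$. Our proof gives no bound on $n$.
\end{remark}

\begin{example}[Some exact values]
If $q\ge3$ is odd and $\delta=1-1/q$, the four quantities in Theorem \ref{exact} equal $\delta(2\delta-1)$. Indeed, suppose that $B$ has density $\beta$. By Cauchy--Schwarz, any two given vertices of a random corner both miss $B$ with probability at least $(1-\beta)^2$. By inclusion--exclusion, the corner density is at least $1-3(1-\beta)+2(1-\beta)^2=\beta(2\beta-1)$. The positive part of this function is convex and non-decreasing, so it lies below $\cdc$. Equality holds for $B=\{(x,y):x\ne y\}\subseteq(\Z/q\Z)^2$.
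\end{example}

The restriction to three letters in Theorem \ref{transfer} is necessary.

\begin{theorem}[No transference on four letters]\label{four}
There are a finite set $C$ and a function $\Psi:C^4\to\R$ with the following properties.
\begin{itemize}
\item[(i)] For all commuting measure-preserving transformations $T_1,T_2,T_3$ of a probability space $(X,\mu)$ and every measurable $\kappa:X\to C$,
$$\int\Psi\big(\kappa(x),\kappa(T_1x),\kappa(T_2x),\kappa(T_3x)\big)\,d\mu(x)\ge0.$$
In particular, $\Psi$ has non-negative mean over the three-dimensional corners in any colouring of $G^3$.
\item[(ii)] For every $n$ there is a random colouring $\chi:\{0,1,2,3\}^n\to C$ such that $\E\,\Psi(\chi(\ell))=-1/2$ for every line $\ell$.
\end{itemize}
\end{theorem}

\subsection{Quantitative results}
\begin{theorem}[Quasipolynomial bounds for the IP Roth constant]\label{quantitative}
There are absolute constants $C_1,c_1>0$ such that, for every countable abelian group $\Gamma$ and every $\delta\in(0,1]$,
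$$\exp\big(-C_1\log^{C_1}(2/\delta)\big)\le\cHJ(\delta)=\cFK(\delta)\le\cIP(3,\delta,\Gamma).$$
Moreover, $\cIP(3,\delta,\Z)\le\exp(-c_1\log^2(1/\delta))$ for $\delta\le c_1$.
\end{theorem}

Here and in Theorem \ref{jllos}, logarithms are to base $2$. The upper bound is the usual transfer of Behrend's example (see \cite{BHK}). We derive it from a lemma that is needed again in Section \ref{proofs}.

\begin{lemma}[Finite groups along IP sets of integers]\label{realize}
Let $G_1,G_2$ be finite abelian groups and let $\eta>0$. There are positive integers $\gamma_1,\gamma_2,\dots$ with the following property. For each $G\in\{G_1,G_2\}$ there are a torus $\T^m$, a measure-preserving map $\rho:\T^m\to G$ and a Borel map $\theta:G^\N\to\T^m$ such that, for every $\alpha$,
$$\PP\big(\rho(x+\gamma_\alpha\theta(h))\ne\rho(x)+h_\alpha\big)\le\eta .$$
Here $(x,h)$ is distributed according to the Haar measure on $\T^m\times G^\N$.
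\end{lemma}

\begin{proof}
Let $Q$ be a large multiple of $|G_1||G_2|$ and put $\gamma_i=Q^{i^2}$. Write $G=\prod_{k=1}^m(q_k^{-1}\Z/\Z)\subseteq\T^m$, and let $\rho$ round the $k$-th coordinate down to a multiple of $q_k^{-1}$. Then $\rho(x+g)=\rho(x)+g$ for $g\in G$.

Represent each $h_j$ by a vector in $[0,1)^m$ and set $\theta(h)=\sum_jh_j/\gamma_j$. For $j<i$ the vector $(\gamma_i/\gamma_j)h_j$ is integral. Hence each coordinate of $\gamma_\alpha\theta(h)-h_\alpha$ is within $\sum_{i<j}\gamma_i/\gamma_j$ of an integer. This sum tends to $0$ as $Q\to\infty$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quantitative}, assuming Theorem \ref{exact}]
In \eqref{envelope}, the $\delta_j$ that are at least $\delta/2$ carry total weight at least $\delta/2$. Thus $\cdc(\delta)\ge\frac\delta2\dc(\frac\delta2)$. The lower bound now follows from Theorems \ref{jllos} and \ref{exact} and from \eqref{trivial}.

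For the upper bound, let $\delta$ be small. Choose an odd $N$ with $\log N\gg\log^2(1/\delta)$ and a progression-free set $B\subseteq G=\Z/N\Z$ of density at least $\delta$. Apply Lemma \ref{realize} and put
$$T(x,h)=(x+\theta(h),h),\qquad A=\rho^{-1}(B)\times G^\N.$$
Since $h_\alpha$ is uniform and independent of $x$, we have $\mu(A\cap T^{-\gamma_\alpha}A\cap T^{-2\gamma_\alpha}A)\le1/N+2\eta$ for every $\alpha$. Let $\eta\to0$.
\end{proof}

\section{Open questions}\label{questions}
Theorem \ref{four} separates lines from commuting transformations. It does not separate commuting IP systems from corners.

\begin{question}[More transformations]
For $d\ge3$, is the optimal constant for $d$ commuting IP systems the convex envelope of the least density of $d$-dimensional corners in finite abelian groups?
\end{question}

The example behind Theorem \ref{four} comes from a non-abelian group. Let $H$ be any finite group, let $K\le H^k$ contain the diagonal, and let $h_1,\dots,h_n$ be independent and uniform in $K$. Then $w\mapsto h_1(w_1)\cdots h_n(w_n)$ sends every line on $k$ letters to a uniform element of $K$.

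\begin{question}[More letters]
Does Theorem \ref{transfer} hold on $k$ letters if corner laws are replaced by the laws obtained from these pairs $(H,K)$ by colouring $H$?
\end{question}

Quasipolynomial bounds in Szemer\'edi's theorem for all lengths were recently announced in \cite{OpenAI}.

\begin{question}[Longer progressions]
Is the optimal constant for $k$-term progressions along IP sets of integers quasipolynomial in $\delta$ for every $k\ge4$?
\end{question}

\section{Averages along combinatorial lines}\label{averages}
From now on $C$ is fixed, as is a non-principal ultrafilter on $\N$. Limits in $n$, and the words ``for most $n$'', refer to this ultrafilter.

We use two standard facts about the Loeb measure on an ultraproduct of finite probability spaces (see, e.g., \cite{ES}). First, every bounded measurable function agrees almost everywhere with the limit of a uniformly bounded sequence of functions on the finite spaces, and its integral is the limit of their integrals. Second, Fubini's theorem holds: a measurable subset of an ultraproduct of product spaces is null exactly when almost all of its sections are null, in either order of the variables.

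\subsection{Models and insensitive factors}
\begin{definition}[Models]
A \emph{model} is a sequence $(X_n,m_n,\chi_n)$ in which $X_n$ is a finite probability space, $m_n\to\infty$, and $\chi_n$ is a map from $\Omega_n=X_n\times L^{m_n}$ to $C$. The factor $L^{m_n}$ carries the uniform measure. We write $(\Omega,\mu)$ for the Loeb space of the $\Omega_n$ and $\chi:\Omega\to C$ for the limit of the $\chi_n$. The Loeb space $(P,\nu)$ of the sets $\{1,\dots,m_n\}$ is the space of \emph{positions}.
\end{definition}

For $i\in P$ and $a\in L$, let $\sigma_i^a$ exchange, at position $i$, the two letters \emph{other than} $a$. This is a measure-preserving involution of $\Omega$, and it acts on functions by composition.

Let $\I_a$ be the $\sigma$-algebra of sets that are fixed, up to null sets, by $\sigma_i^a$ for $\nu$-almost every $i$. For example, a function is $\I_a$-measurable if it depends only on $x\in X_n$ and on the set of positions that carry the letter $a$. Put
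$$\I=\I_0\cap\I_1\cap\I_2,\qquad\J_a=\bigvee_{b\ne a}\I_b.$$
Let $M_a$ be the self-adjoint contraction of $L^2(\mu)$ induced by the operators $\frac1{m_n}\sum_i\sigma_i^a$ on $\Omega_n$.

\begin{lemma}[Pairwise independence]\label{pairwise}
In every model the following hold.
\begin{itemize}
\item[(i)] Every $\sigma_i^a$ maps each of $\I_0,\I_1,\I_2,\I$ onto itself, and so commutes with the corresponding conditional expectations.
\item[(ii)] If $a\ne b$, then $\I_a\cap\I_b=\I$, and $\E(u\mid\I_b)=\E(u\mid\I)$ for all $u\in L^1(\I_a)$.
\item[(iii)] The operators $4^{-N}(1+M_0)^N(1+M_1)^N$ converge strongly to $\E(\cdot\mid\I)$.
\end{itemize}
\end{lemma}

\begin{proof}
Exchanges at different positions commute, and $\nu$ has no atoms. This gives (i). It also shows that the commutator of the $n$-th approximants to $M_a$ and $M_b$ has norm at most $2/m_n$, so $M_a$ and $M_b$ commute.

We have $\int\|\sigma_i^au-u\|_2^2\,d\nu(i)=2\langle u-M_au,u\rangle$. Hence the fixed space of $M_a$ is $L^2(\I_a)$, and $2^{-N}(1+M_a)^N\to\E(\cdot\mid\I_a)$ strongly. These three projections therefore commute, and the product of two of them is $\E(\cdot\mid\I_a\cap\I_b)$. Finally $\I_a\cap\I_b=\I$, because $\sigma_i^a\sigma_i^b\sigma_i^a$ is the third exchange at position $i$.
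\end{proof}

\subsection{Random lines}
For $t\le m/2$, let $\cL_{m,t}$ be the following distribution on lines in $L^m$. Choose $s$ uniformly from $\{1,\dots,t\}$, place wildcards at a uniformly random set of $s$ positions, and fill the other positions with independent uniform letters. Conditionally on any value of $s$, and for each $a\in L$,
\begin{equation}\label{marginal}
\ell(a)\text{ is within }O(t/\sqrt m)\text{ of uniform in total variation.}
\end{equation}
Indeed, given the number of occurrences of $a$, the word $\ell(a)$ is uniform. This number is distributed as $s+\mathrm{Bin}(m-s,\frac13)$, and shifting such a binomial variable by one changes its law by $O(m^{-1/2})$.

For bounded functions $f_a=\lim_nf_{a,n}$ on $\Omega$, define
$$\Lambda_t(f_0,f_1,f_2)=\lim_n\ \E_{x\in X_n}\E_{\ell\sim\cL_{m_n,t}}\prod_{a\in L}f_{a,n}(x,\ell(a)).$$
By \eqref{marginal}, this does not depend on the representatives, and
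\begin{equation}\label{continuity}
|\Lambda_t(f_0,f_1,f_2)|\le\min_a\|f_a\|_1\qquad\text{if all }|f_a|\le1.
\end{equation}

\begin{lemma}[Limit formula on the insensitive factors]\label{formula}
For $a\in L$, let $\zeta_a$ be an $\I_a$-measurable map from $\Omega$ to a compact metric space $Y$. Let $\mu_{a,\omega}$ be its conditional law given $\I$. Then for all continuous $F_0,F_1,F_2:Y^2\to\R$,
\begin{multline*}
\lim_{t\to\infty}\Lambda_t\big(F_0(\zeta_1,\zeta_2),F_1(\zeta_0,\zeta_2),F_2(\zeta_0,\zeta_1)\big)\\
=\int_\Omega\int_{Y^3}F_0(y_1,y_2)F_1(y_0,y_2)F_2(y_0,y_1)\prod_{a\in L}d\mu_{a,\omega}(y_a)\,d\mu(\omega).
\end{multline*}
\end{lemma}

\begin{proof}
For $a\ne b$, consider the Markov operator that changes a uniformly chosen occurrence of $a$ into $b$, and does nothing if there is none. Given $\ell(a)$ and $s$, the wildcards of $\ell$ form a uniform $s$-subset of the positions carrying $a$. So $s$ steps of this operator lead from $\ell(a)$ to $\ell(b)$. By \eqref{marginal} it induces a contraction $V_{ab}$ of $L^2(\mu)$, and for bounded $u,v$,
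\begin{equation}\label{markov}
\lim_n\E\big(v_n(x,\ell(a))\,u_n(x,\ell(b))\mid s\big)=\int v\cdot V_{ab}^su\,d\mu.
\end{equation}
Let $a'$ be the third letter. Taking $s=1$ in \eqref{markov}, we find for real $u$ that
$$2\langle u-V_{ab}u,u\rangle=\frac32\int\|\sigma_i^{a'}u-u\|_2^2\,d\nu(i).$$
Thus the fixed space of $V_{ab}$ is $L^2(\I_{a'})$. By \eqref{markov}, a bounded $\I_{a'}$-measurable function takes asymptotically the same value at $\ell(a)$ and at $\ell(b)$, in mean square.

By the Stone--Weierstrass theorem we may assume that each $F_a$ is a product of two functions of one variable. Let $u_b\in L^\infty(\I_b)$ be the product of the two factors that involve $\zeta_b$. By the previous paragraph, both factors of $u_1$ and both factors of $u_2$ may be evaluated at $\ell(0)$, and both factors of $u_0$ at $\ell(1)$. The average is therefore
$$\int u_1u_2\cdot\frac1t\sum_{s=1}^tV_{01}^su_0\,d\mu.$$
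By the mean ergodic theorem it converges to $\int u_1u_2\,\E(u_0\mid\I_2)\,d\mu$. Two applications of Lemma \ref{pairwise}(ii) turn this into $\int\prod_b\E(u_b\mid\I)\,d\mu$, as required.
\end{proof}

\section{Characteristic factors for averages along lines}\label{characteristic}
Fix $\Psi:C^3\to\R$ and $\varepsilon>0$. Call a model \emph{bad} if, for most $n$, every line $\ell$ in $L^{m_n}$ satisfies
$$\E_{x\in X_n}\Psi\big((\chi_n(x,\ell(a)))_{a\in L}\big)\le-\varepsilon.$$
For $c\in C$ put $f^c=1_{\{\chi=c\}}$ and $f_a^c=\E(f^c\mid\J_a)$.

\begin{proposition}[Reduction to the insensitive factors]\label{sated}
Suppose that a bad model exists. Then for every $\eta>0$ there is a bad model in which, for all $c_0,c_1,c_2\in C$,
$$\limsup_{t\to\infty}\big|\Lambda_t(f^{c_0},f^{c_1},f^{c_2})-\Lambda_t(f_0^{c_0},f_1^{c_1},f_2^{c_2})\big|\le3\eta.$$
\end{proposition}

\begin{proof}
Define the energy of a model to be $\sum_{a,c}\|f_a^c\|_2^2$. It is at most $3$. Choose a bad model whose energy differs by less than $\eta^2$ from the supremum over all bad models.

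Suppose that the conclusion fails for this model. We telescope the difference into three terms, one of which has upper limit greater than $\eta$ in absolute value. The three cases are symmetric, so assume that
$$\limsup_{t\to\infty}|\Lambda_t(g,g_1,g_2)|>\eta,\qquad g=f^c-f_0^c,$$
for some colour $c$ and some real functions with $|g_1|,|g_2|\le1$. We construct a bad model whose energy is larger by at least $\eta^2$.

\emph{The new model.} Fix representatives of $g,g_1,g_2$ that are bounded by $1$. Let $t_n$ be the largest $t\le m_n^{1/4}$ for which the $n$-th average in the definition of $\Lambda_t(g,g_1,g_2)$ exceeds $\eta$ in absolute value. It exists for most $n$, and $t_n\to\infty$. Put $r_n=\lfloor\sqrt{t_n}\rfloor$. We now drop the index $n$ from $m,t,r$.

Let $X_n'$ be the space of triples $(x,\ell,J)$. Here $x\in X_n$, the line $\ell\sim\cL_{m,t}$ is independent of $x$, and $J$ is a uniformly random sequence of $r$ distinct non-wildcard positions of $\ell$. For $v\in L^r$ define two lines in $L^m$.
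\begin{itemize}
\item $\ell[v]$ is obtained from $\ell$ by writing $v$ along $J$.
\item $\ell\langle v\rangle$ is obtained in the same way, except that each $0$ in $v$ is written as a wildcard.
\end{itemize}
These two lines have the same point at $0$. Define $\pi_n:X_n'\times L^r\to\Omega_n$ by
$$\pi_n(x,\ell,J,v)=(x,\ell[v](0))=(x,\ell\langle v\rangle(0)).$$
The new model is $(X_n',r_n,\chi_n\circ\pi_n)$, and we mark its objects with primes. It is bad, because $\pi_n$ sends a line in $L^r$ to a line in $L^m$ that depends on $(\ell,J)$ but not on $x$.

\emph{The old factors survive.} When $v$ is uniform, $\ell[v]$ has law $\cL_{m,t}$, and a uniformly chosen entry $j$ of $J$ is a uniform non-wildcard position of $\ell[v]$. By \eqref{marginal}, the pair $(\ell[v](0),j)$ is within $o(1)$ of a uniform word together with an independent uniform position. Hence the limit map $\pi:\Omega'\to\Omega$ preserves measure, and for bounded $u$,
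$$\int\|\sigma_i^a(u\circ\pi)-u\circ\pi\|_2^2\,d\nu'(i)=\int\|\sigma_i^au-u\|_2^2\,d\nu(i).$$
It follows that $\pi^{-1}\I_a\subseteq\I_a'$ and $\pi^{-1}\J_a\subseteq\J_a'$. So no term of the energy decreases. By Pythagoras, the term indexed by $(0,c)$ increases by $\|\E(g\circ\pi\mid\J_0')\|_2^2$.

\emph{The energy increases.} We claim that the law of $\ell\langle v\rangle$ is within $o(1)$ of $\cL_{m,t}$. Both laws are invariant under permuting the positions and under exchanging $1$ and $2$ at any one position. So it suffices to compare the joint laws of the numbers of wildcards and zeros. Condition on the number $k\le r$ of zeros in $v$. The two pairs are then
$$\big(s+k,\ \mathrm{Bin}(m-s-r,\tfrac13)\big)\qquad\text{and}\qquad\big(s,\ \mathrm{Bin}(m-s,\tfrac13)\big),$$
with $s$ uniform in $\{1,\dots,t\}$. Their distance is $O(r/t+r/\sqrt m)=o(1)$, which proves the claim.

Let $u_2$ and $u_1$ be the functions on $\Omega'$ represented by
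$$g_{1,n}(x,\ell\langle v\rangle(1))\qquad\text{and}\qquad g_{2,n}(x,\ell\langle v\rangle(2)),$$
respectively. The first depends on $v$ only through the positions of its $2$'s, so $u_2$ is $\I_2'$-measurable. Likewise $u_1$ is $\I_1'$-measurable. By the claim and the choice of $t_n$,
$$\Big|\int(g\circ\pi)\,u_1u_2\,d\mu'\Big|\ge\eta.$$
Since $u_1u_2$ is $\J_0'$-measurable and bounded by $1$, we get $\|\E(g\circ\pi\mid\J_0')\|_2\ge\eta$. This contradicts the choice of the model.
\end{proof}

\section{The joint distribution of the insensitive factors}\label{joint}
Fix any model. The factors $\I_0,\I_1,\I_2$ are pairwise independent over $\I$, but they need not be jointly independent. We show that all of their dependence comes from an equation $z_0+z_1+z_2=0$ in a compact abelian group.

\begin{definition}[Characters]
A \emph{character} is a triple $\varphi=(\varphi_0,\varphi_1,\varphi_2)$ of functions of modulus one such that $\varphi_a$ is $\I_a$-measurable and $\varphi_0\varphi_1\varphi_2=1$. Let $\cZ_a$ be the $\sigma$-algebra generated by the $a$-th components of all characters.
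\end{definition}

The characters form a group, so their $a$-th components span a dense subspace of $L^2(\cZ_a)$. Every $\I$-measurable function of modulus one is such a component. Hence $\I\subseteq\cZ_a\subseteq\I_a\cap\J_a$.

\begin{proposition}[Structure of the dependence]\label{structure}
For all $a\in L$ and $u\in L^2(\I_a)$ we have $\E(u\mid\J_a)=\E(u\mid\cZ_a)$.
\end{proposition}

\begin{proof}
By symmetry take $a=0$. Let $H$ be the orthogonal complement of $L^2(\cZ_0)$ in $L^2(\I_0)$. Fix a real $\I_2$-measurable function $g$ with $|g|\le1$, and define $K:L^2(\I_0)\to L^2(\I_1)$ by
$$Ku=\E(ug\mid\I_1),\qquad\text{so that}\qquad K^*v=\E(vg\mid\I_0).$$
Products of bounded $\I_1$- and $\I_2$-measurable functions span a dense subspace of $L^2(\J_0)$. So it suffices to show that $K$ vanishes on $H$. Suppose that it does not.

\emph{Step 1: a stable module.} By Lemma \ref{pairwise}(ii), every character satisfies
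$$K\varphi_0=\overline{\varphi_1}\,\E(\overline{\varphi_2}g\mid\I),\qquad K^*\overline{\varphi_1}=\varphi_0\,\E(\varphi_2g\mid\I).$$
Both $K$ and $K^*$ commute with multiplication by $L^\infty(\I)$. Hence $K^*K$ preserves $L^2(\cZ_0)$, and therefore also $H$. For some $\tau>0$, the spectral subspace $N\subseteq H$ of $K^*K|_H$ for the interval $[\tau,1]$ is non-zero.

Write $\sigma_i=\sigma_i^2$. By a \emph{module} we mean a closed subspace that is invariant under multiplication by $L^\infty(\I)$. Call a module \emph{stable} if $\sigma_i$ preserves it for almost every $i$. By Lemma \ref{pairwise}(i), every $\sigma_i$ permutes the characters and so preserves $H$. For almost every $i$ we have $\sigma_ig=g$, and then $\sigma_i$ commutes with $K$ and $K^*$. Thus $N$ is a stable module.

\emph{Step 2: finite rank.} A \emph{frame} of length $r\ge1$ over a set $E\in\I$ of positive measure is a tuple $e_1,\dots,e_r\in N$ with
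$$\E(e_k\overline{e_l}\mid\I)=1_{k=l}1_E.$$
By Lemma \ref{pairwise}(ii), the same identities hold with $\I_1$ in place of $\I$. The conditional Bessel inequality then gives $\sum_k|Ke_k|^2\le1_E$. On the other hand $\|Ke_k\|_2^2\ge\tau\mu(E)$. So every frame has length at most $1/\tau$.

Let $N'\subseteq N$ be a non-zero stable module. It contains a frame of length one: divide a non-zero $v\in N'$ by $\E(|v|^2\mid\I)^{1/2}$ on the set where this is positive. (Truncating the multiplier shows that the quotient lies in $N'$.) Take a frame of maximal length in $N'$, over a set $E$. It generates $1_EN'$. Otherwise some remainder $v-\sum_k\E(v\overline{e_k}\mid\I)e_k$ with $v\in1_EN'$ would be non-zero, and normalizing it would give a longer frame over a subset of $E$. Since $E\in\I$, the module $1_EN'$ is stable.

Thus every non-zero stable submodule of $N$ contains a frame that generates a stable module. Among all such frames choose one of minimal length $r$. Write it as a column vector $e$, over the set $E$.

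\emph{Step 3: commutativity.} For $i\in P$ put $U_i=\E((\sigma_ie)e^*\mid\I)$. This is an $r\times r$ matrix of bounded $\I$-measurable functions. For almost every $i$ we have $\sigma_ie=U_ie$, and $U_i$ is unitary on $E$.

By the definition of $\I$, for each fixed $i$ we have $\sigma_jU_i=U_i$ for almost every $j$. We want to exchange the roles of $i$ and $j$. The function $(i,j)\mapsto\|\sigma_jU_i-U_i\|_1$ is Loeb measurable on the ultraproduct of the sets $\{1,\dots,m_n\}^2$. To see this, replace $e$ by a bounded approximation and $\E(\cdot\mid\I)$ by one of the operators in Lemma \ref{pairwise}(iii). The resulting function of $(i,j)$ is a limit of functions on the finite sets, and the original function is recovered from these by pointwise limits.

By Fubini's theorem, almost every pair $(i,j)$ satisfies both $\sigma_jU_i=U_i$ and $\sigma_iU_j=U_j$. For almost every pair we therefore have
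$$U_iU_je=\sigma_j\sigma_ie=\sigma_i\sigma_je=U_jU_ie.$$
Multiply by $e^*$ and condition on $\I$. Using Fubini's theorem again, for almost every $i$ the matrix $U_i$ commutes on $E$ with $U_j$ for almost every $j$.

Fix such an $i$, and suppose that $U_i$ is not a scalar matrix almost everywhere on $E$. For a suitable arc of the circle with rational endpoints, the spectral projection $\Pi$ of $U_i$ then has constant rank $r'$, with $0<r'<r$, on a set $E'\in\I$ of positive measure. The matrix $\Pi$ is $\I$-measurable and commutes with almost every $U_j$. Hence
$$\sigma_j(1_{E'}\Pi e)=U_j(1_{E'}\Pi e)\qquad\text{for almost every }j.$$
So the entries of $1_{E'}\Pi e$ generate a non-zero stable module, in which all frames have length at most $r'$. This contradicts the minimality of $r$. We conclude that, for almost every $i$,
$$\sigma_ie_1=h_ie_1,$$
where $h_i$ is $\I$-measurable and $|h_i|=1$ on $E$.

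\emph{Step 4: a new character.} The function $|e_1|$ is fixed by almost every $\sigma_i$, so it is measurable with respect to $\I_0\cap\I_2=\I$. Hence $|e_1|=1_E$. The function $v=Ke_1\in L^2(\I_1)$ is non-zero and satisfies $\sigma_iv=h_iv$ for almost every $i$. So $|v|$ is $\I$-measurable for the same reason.

On the set $E_0=\{v\ne0\}\subseteq E$ put $\varphi_0=e_1$ and $\varphi_1=\overline v/|v|$, and put $\varphi_0=\varphi_1=1$ elsewhere. The product $\varphi_0\varphi_1$ is fixed by almost every $\sigma_i$, so it is $\I_2$-measurable. Thus $(\varphi_0,\varphi_1,\overline{\varphi_0\varphi_1})$ is a character. But then the non-zero function $1_{E_0}e_1=1_{E_0}\varphi_0$ lies in both $H$ and $L^2(\cZ_0)$, a contradiction.
\end{proof}

In additive notation, a list of $r$ characters is a triple of $\cZ_a$-measurable maps $z_a:\Omega\to\T^r$ with $z_0+z_1+z_2=0$.

\begin{lemma}[Equidistribution of characters]\label{haar}
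For almost every $\omega$ there are a closed subgroup $Z\le\T^r$ and points $y_0,y_1,y_2\in\T^r$ with sum zero such that, for each $a$, the conditional law of $z_a$ given $\I$ at $\omega$ is uniform on $y_a+Z$.
\end{lemma}

\begin{proof}
For a character $\varphi$ put $\beta_a=\E(\varphi_a\mid\I)$. By Lemma \ref{pairwise}(ii),
$$\beta_0=\E(\overline{\varphi_1\varphi_2}\mid\I_1)=\overline{\varphi_1\beta_2}.$$
So $|\beta_0|=|\beta_2|$, and by symmetry all three moduli agree. Conditioning on $\I$ gives $\beta_0=\overline{\beta_1\beta_2}$. Hence the common modulus is $0$ or $1$, and $\beta_0\beta_1\beta_2=1$ where it is $1$.

Apply this to $\varphi_a=e^{2\pi\mathrm{i}\,k\cdot z_a}$ for all $k\in\Z^r$, and fix a typical $\omega$. The $k$ for which the modulus is $1$ form a subgroup of $\Z^r$. Let $Z$ be its annihilator. The conditional law of $z_a$ is supported on a coset $y_a+Z$, and its other Fourier coefficients vanish, so it is uniform on that coset. The identity $\beta_0\beta_1\beta_2=1$ gives $y_0+y_1+y_2\in Z$. Adjust $y_0$ to make the sum zero.
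\end{proof}

\section{Proof of Theorems \ref{transfer} and \ref{exact}}\label{proofs}
We first describe the laws that will arise. Let $\Sigma$ be a finite set, and write $\operatorname{Prob}(\cdot)$ for the probability measures on a finite set. Suppose that we are given
\begin{itemize}
\item a map $\Phi:\Sigma^3\to\operatorname{Prob}(C)$;
\item continuous maps $p_a:\T^r\to\operatorname{Prob}(\Sigma)$ for $a\in L$;
\item a closed subgroup $Z\le\T^r$ and points $y_0,y_1,y_2\in\T^r$ with sum zero.
\end{itemize}
Choose $x_a$ uniformly from $y_a+Z$, independently for $a\in L$, and put $x_a'=x_a-(x_0+x_1+x_2)$. Next choose six independent labels $s_a\sim p_a(x_a)$ and $s_a'\sim p_a(x_a')$. Finally choose three independent colours
\begin{equation}\label{experiment}
c_0\sim\Phi(s_0',s_1,s_2),\qquad c_1\sim\Phi(s_0,s_1',s_2),\qquad c_2\sim\Phi(s_0,s_1,s_2').
\end{equation}

\begin{lemma}[Finite models]\label{finite}
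The law of $(c_0,c_1,c_2)$ in \eqref{experiment} is a limit of convex combinations of corner laws.
\end{lemma}

\begin{proof}
Let $Z[q]$ be the finite group of $q$-torsion points of $Z$. Put $G=Z[q]\times\Z/q\Z$, and let $\rho:G\to Z[q]$ be the projection. For all $a\in L$ and $g\in G$, choose independent labels $s_a(g)\sim p_a(y_a+\rho(g))$. Then colour the points of $G^2$ independently by
$$\kappa(g_1,g_2)\sim\Phi\big(s_0(-g_1-g_2),s_1(g_1),s_2(g_2)\big).$$

Consider a uniform corner $(g_1,g_2),(g_1+h,g_2),(g_1,g_2+h)$, and put $g_0=-g_1-g_2-h$. Then $g_0,g_1,g_2$ are independent and uniform. The $a$-th vertex uses the label $s_a(g_a+h)$ and the two labels $s_b(g_b)$ with $b\ne a$. If $x_a=y_a+\rho(g_a)$, then $x_a'=y_a+\rho(g_a+h)$.

When $h\ne0$, the six labels are independent and the three vertices are distinct. So the expected corner law of $\kappa$ is within $1/q$ of the law \eqref{experiment} with $Z[q]$ in place of $Z$. As $q$ runs through the factorials, the uniform measure on $Z[q]$ converges weakly to the one on $Z$. Since the $p_a$ are continuous, the lemma follows.
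\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
Assume (ii) and let $\kappa:G^2\to C$. Choose $x,y,h_1,\dots,h_n$ independently and uniformly in $G$, and put
$$\chi(w)=\kappa\Big(x+\sum_{w_i=1}h_i,\ y+\sum_{w_i=2}h_i\Big).$$
For every line $\ell$, the law of $\chi(\ell)$ is the corner law of $\kappa$. This gives (i).

Now assume (i), and suppose that (ii) fails for some $\varepsilon$. The counterexamples for $n=1,2,\dots$ form a bad model. Let $\eta>0$ and pass to the bad model given by Proposition \ref{sated}.

\emph{Finite approximation.} Choose a finite set $\Sigma$, $\I_a$-measurable maps $\xi_a:\Omega\to\Sigma$, and a map $\Phi=(\Phi^c)_{c\in C}:\Sigma^3\to\operatorname{Prob}(C)$ such that
\begin{equation}\label{approx1}
\big\|\E(f^c\mid\I_0\vee\I_1\vee\I_2)-\Phi^c(\xi_0,\xi_1,\xi_2)\big\|_1\le\eta\qquad(c\in C).
\end{equation}
This is possible by martingale convergence: let $\Phi$ be the conditional law of $\chi$ given sufficiently fine finite partitions. By martingale convergence and approximation by continuous functions, there are also a finite list of characters $z_a:\Omega\to\T^r$ and continuous maps $p_a=(p_a^s)_{s\in\Sigma}:\T^r\to\operatorname{Prob}(\Sigma)$ with
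\begin{equation}\label{approx2}
\sum_{s\in\Sigma}\big\|\PP(\xi_a=s\mid\cZ_a)-p_a^s(z_a)\big\|_1\le\eta\qquad(a\in L).
\end{equation}

By Proposition \ref{structure},
$$\E\big(\Phi^c(\xi_0,\xi_1,\xi_2)\mid\J_0\big)=\sum_s\Phi^c(s,\xi_1,\xi_2)\,\PP(\xi_0=s\mid\cZ_0).$$
Since $z_0=-z_1-z_2$, the function $f_0^c$ is therefore within $2\eta$ in $L^1$ of
$$F_0^c=\sum_s\Phi^c(s,\xi_1,\xi_2)\,p_0^s(-z_1-z_2).$$
Define $F_1^c$ and $F_2^c$ symmetrically. By \eqref{continuity} and Proposition \ref{sated},
\begin{equation}\label{nine}
\limsup_{t\to\infty}\big|\Lambda_t(f^{c_0},f^{c_1},f^{c_2})-\Lambda_t(F_0^{c_0},F_1^{c_1},F_2^{c_2})\big|\le9\eta.
\end{equation}

\emph{The limit.} Put $\zeta_a=(\xi_a,z_a)$. Each $F_a^c$ is a continuous $[0,1]$-valued function of the two $\zeta_b$ with $b\neq a$. By Lemma \ref{formula}, the limit of $\Lambda_t(F_0^{c_0},F_1^{c_1},F_2^{c_2})$ is computed by choosing $\omega\sim\mu$ and then sampling the three $\zeta_a$ independently from their conditional laws $\mu_{a,\omega}$.

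Let $\tilde\mu_{a,\omega}$ be the law under which $z_a$ has the same marginal and $\xi_a$ is then drawn from $p_a(z_a)$. Both $\I$ and $z_a$ are contained in $\cZ_a$. So \eqref{approx2} remains true when we condition on $\I$ and $z_a$ instead of on $\cZ_a$. Hence the total variation distance between $\mu_{a,\omega}$ and $\tilde\mu_{a,\omega}$ has mean at most $\eta$. Replacing all three laws changes the limit by at most $3\eta$.

By Lemma \ref{haar}, the resulting expression is $\int\lambda_\omega(c_0,c_1,c_2)\,d\mu(\omega)$, where almost every $\lambda_\omega$ is a law of the form \eqref{experiment}. Lemma \ref{finite} and (i) give $\int\Psi\,d\lambda_\omega\ge0$. Together with \eqref{nine}, this yields
$$\liminf_{t\to\infty}\sum_{c_0,c_1,c_2}\Psi(c_0,c_1,c_2)\,\Lambda_t(f^{c_0},f^{c_1},f^{c_2})\ge-12\eta\sum_{C^3}|\Psi|.$$
Since the model is bad, the sum on the left is at most $-\varepsilon$ for every $t$. This is a contradiction when $\eta$ is small.
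\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
At $\delta=0$ all four quantities are $0$, and at $\delta=1$ they are all $1$. Let $0<\delta<1$. By \eqref{trivial} it suffices to prove that $\cdc(\delta)\le\cHJ(\delta)$ and $\cFK(\delta,\Z)\le\cdc(\delta)$.

For the first inequality, let $\psi$ be an affine function supporting $\cdc$ at $\delta$. It is non-decreasing, because $\cdc$ is convex, non-negative and zero at $0$. Take $C=\{0,1\}$ and
$$\Psi(c_0,c_1,c_2)=c_0c_1c_2-\psi(c_0).$$
Condition (i) of Theorem \ref{transfer} holds because $\psi\le\dc$. Given $\varepsilon>0$, take $n$ from condition (ii). A family $(A_w)_{w\in L^n}$ of events of measure at least $\delta$ defines the random colouring $\chi(w)=1_{A_w}$. So some line satisfies
$$\mu(A_{\ell(0)}\cap A_{\ell(1)}\cap A_{\ell(2)})\ge\psi(\mu(A_{\ell(0)}))-\varepsilon\ge\cdc(\delta)-\varepsilon.$$

For the second inequality, let $\tau\delta_1+(1-\tau)\delta_2=\delta$ and $\eta>0$. For $j=1,2$ choose $B_j\subseteq G_j^2$ with density at least $\delta_j$ and corner density at most $\dc(\delta_j)+\eta$. Apply Lemma \ref{realize}. On $\T^m\times\T^m\times G_j^\N$ define the commuting maps
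$$T(x,y,h)=(x+\theta(h),y,h),\qquad S(x,y,h)=(x,y+\theta(h),h),$$
and let $A_j=\{(x,y,h):(\rho(x),\rho(y))\in B_j\}$. This set has measure at least $\delta_j$. For every $\alpha$, the set $A_j\cap T^{-\gamma_\alpha}A_j\cap S^{-\gamma_\alpha}A_j$ has measure at most $\dc(\delta_j)+3\eta$.

The two systems share the sequence $(\gamma_i)$. Their disjoint union, with weights $\tau$ and $1-\tau$, shows that
$$\cFK(\delta,\Z)\le\tau\dc(\delta_1)+(1-\tau)\dc(\delta_2)+3\eta.$$
By \eqref{envelope}, this completes the proof.
\end{proof}

\appendix
\section{Four letters}
\begin{proof}[Proof of Theorem \ref{four}]
Let $C=\mathbb{F}_2^6$, with coordinates named $n_1$, $n_2$, $n_3$, $n_{12}$, $n_{13}$, $n_{23}$. For a quadruple $(c_0,c_1,c_2,c_3)\in C^4$ and a coordinate $F$, put $\Delta_aF=F(c_a)-F(c_0)$. Call the quadruple \emph{consistent with parity $s\in\mathbb{F}_2$} if
\begin{gather}
\Delta_an_b=s\,1_{a=b}\qquad(1\le a,b\le3),\label{A1}\\
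\Delta_2n_{12}=\Delta_3n_{13},\qquad\Delta_1n_{13}=\Delta_2n_{23},\label{A2}\\
\Delta_1n_{12}+\Delta_3n_{23}=s\,n_2(c_0).\label{A3}
\end{gather}
Let $\Psi$ be $0$ on quadruples that are consistent with parity $0$, be $-1$ on those consistent with parity $1$, and be $3$ on all others.

\emph{Property (i).} Regard the coordinates as functions on $X$ through $\kappa$. Then $\Delta_aF=F\circ T_a-F$, and these three operators commute. Suppose that the quadruples based at $x$, $T_1x$, $T_2x$ and $T_3x$ are all consistent. We claim that the parity $s(x)$ is $0$.

By \eqref{A1},
$$s(T_2x)-s(x)=\Delta_2\Delta_1n_1(x)=\Delta_1\Delta_2n_1(x)=0.$$
Applying $\Delta_1$ and $\Delta_3$, respectively, to the two equations in \eqref{A2} gives
$$\Delta_1\Delta_2n_{12}(x)=\Delta_1\Delta_3n_{13}(x)=\Delta_2\Delta_3n_{23}(x).$$
Now apply $\Delta_2$ to \eqref{A3} at $x$. The left side vanishes, since we work in characteristic two. The right side is $s(x)\Delta_2n_2(x)=s(x)^2$. This proves the claim.

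Hence, whenever the quadruple at $x$ is consistent with parity $1$, the quadruple at some $T_ax$ is inconsistent. The first event therefore has at most three times the probability of inconsistency, which is (i).

\emph{Property (ii).} Colour words of any length as follows, with all counts taken modulo $2$. Let $n_a$ be the number of occurrences of $a$, and let $n_{ab}$ be the number of pairs $i<j$ with $w_i=a$ and $w_j=b$.

Take a word with $s\ge0$ wildcards and substitute $0,1,2,3$ for them. The resulting quadruple is consistent with parity $s$. Equation \eqref{A1} is clear. The two sides of the first equation in \eqref{A2} both count pairs of the form $(1,*)$, and those of the second both count pairs $(*,3)$. The left side of \eqref{A3} counts the pairs $(*,2)$ and $(2,*)$, and there are $s\,n_2$ of these.

To define $\chi$, choose a uniformly random subset of $\{1,\dots,n\}$, and give each word the colour of its restriction to this subset. Every line then receives a consistent quadruple, whose parity is $1$ with probability $1/2$. This gives (ii).
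\end{proof}

\end{document}
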